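\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{corr}[thm]{Corollary}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title{On the prescription of $Q$-curvatures of higher order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth function on a closed manifold of dimension $n\ge5$ is Branson's $Q$-curvature $Q_{2N}$ of some Riemannian metric, for every $N$ with $4\le 2N\le n$. In particular, there is no topological obstruction to positive $Q$-curvature, and every such manifold carries metrics of constant $Q$-curvature of each sign. The statement is false for $N=1$ and for $n=4$. The proof rests on Juhl's recursive formula for $Q$-curvatures and on the factorization of GJMS-operators. In the subcritical case with $N$ odd, it also uses the instability of the Schwarzschild metric.
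\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Which functions on a closed manifold $M^n$ are curvatures of Riemannian metrics? For the scalar curvature and $n\ge3$, the answer is due to Kazdan and Warner \cite{KW}. Every function which is negative somewhere occurs, and all functions occur if and only if $M$ admits a metric of positive scalar curvature. The latter condition is restrictive. It excludes tori \cite{SY}, \cite{GrL} and certain exotic spheres \cite{Hit}.

The scalar curvature is the first member of a sequence of curvature quantities. For $2N\le n$, let $P_{2N}=\Delta^N+LOT$ be the conformally covariant power of the Laplacian constructed in \cite{GJMS}; our convention is that $-\Delta\ge0$. We set
$$
L=(-1)^NP_{2N},\qquad \alpha=\frac n2-N .
$$
Branson's curvature $Q=Q_{2N}$ is defined by $L(1)=\alpha Q$ in the \emph{subcritical} case $\alpha>0$, and by continuation in the dimension in the \emph{critical} case $\alpha=0$ \cite{Br}. The respective transformation laws are
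\begin{equation}\label{law}
\alpha\, Q(u^{2/\alpha}g)=u^{-\frac{n+2N}{n-2N}}L(g)u,\qquad e^{nv}Q(e^{2v}g)=Q(g)+L(g)v .
\end{equation}
In terms of the Schouten tensor $\mathsf P$ and its trace $\mathsf J$,
$$
Q_2=\mathsf J,\qquad Q_4=\frac n2\mathsf J^2-2|\mathsf P|^2-\Delta\mathsf J .
$$
The complexity of $Q_{2N}$ grows quickly with $N$. With geometric applications in mind, Juhl \cite{J1} proposed recursive formulas for all $P_{2N}$ and $Q_{2N}$. They were proved in \cite{J2}, \cite{J3} and \cite{FG2}.

The prescription of $Q$-curvature has mostly been studied in a fixed conformal class. In the critical case, metrics of constant $Q$-curvature exist under conditions on $\ker L$ and on $\int Q$ \cite{CY}, \cite{DM}, \cite{Nd}. In the subcritical case, the existence theorems assume positivity of curvatures, or of $L$ and its Green function \cite{GM}, \cite{HY}, \cite{MV}, \cite{MN}. Lin and Yuan \cite{LY} let the conformal class vary (see also \cite{CLY}). They proved that $g\mapsto Q_4(g)$ is locally surjective away from certain singular metrics. They also proved that a metric with $Q_4\ge0$ which is close to a flat one is flat. These results run parallel to the theory of scalar curvature, and one might expect similar global obstructions. To our knowledge, it was not known whether the torus $T^5$ has a metric with $Q_4>0$.

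We show that there are no obstructions at all.

\begin{thm}\label{main}
Let $M$ be a closed manifold of dimension $n\ge5$, and let $4\le2N\le n$. Then for every $f\in C^\infty(M)$ there is a smooth metric $g$ on $M$ with $Q_{2N}(g)=f$.
\end{thm}

\begin{corr}
Every closed manifold of dimension $n\ge5$ carries metrics with $Q_{2N}=1$, with $Q_{2N}=0$ and with $Q_{2N}=-1$, for each $N$ with $4\le 2N\le n$.
\end{corr}

In the range $2N\le n$, Theorem \ref{main} is sharp. It fails for $N=1$. For $n=4$, the formula $\int Q_4=8\pi^2\chi(M)-\frac14\int|\mathrm{Weyl}|^2$ excludes $Q_4>0$ if $\chi(M)\le0$.

Since $Q(t^2g)=t^{-2N}Q(g)$, Theorem \ref{main} is a consequence of the following two results, whose hypotheses on $M$ and $N$ are the same.

\begin{thm}\label{down}
If $f<Q(g)$ everywhere, then $f$ is the $Q$-curvature of a smooth metric.
\end{thm}

\begin{thm}\label{up}
$M$ carries a metric with $Q>0$.
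\end{thm}

Theorem \ref{down} is a perturbative result. Theorem \ref{up} is the main point, and its proof depends on the case.
\begin{itemize}
\item For even $N<\frac n2$, a product of cusped hyperbolic surfaces carries a compactly supported function $u\ge0$ with $Lu\ge0$. This positivity spreads over all of $M$.
\item For $N=\frac n2$, long necks make the total $Q$-curvature positive.
\item For odd $N<\frac n2$, the unstable mode of the Schwarzschild metric \emph{increases} the total $Q$-curvature. We place such metrics along one very long curve. The result is a metric on $S^n$ for which $L$ is positive but violates the maximum principle. Many small copies of this sphere are then inserted into $M$.
\end{itemize}

Several ideas come from elsewhere. The corrugations in Section \ref{s-down} go back to Nash \cite{Na}. Theorem \ref{down} and the strategy of spreading a local model over a manifold are modelled on Lohkamp's work on negative curvature \cite{Lo1}, \cite{Lo2}. The Schwarzschild instability is due to Gross, Perry and Yaffe \cite{GPY}. The averaging of many small obstacles is in the spirit of \cite{CM}. A counterexample to a strong maximum principle for $P_6$ was given in \cite{GLW}; here we need examples on spheres, and for all odd $N\ge3$.

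The paper is organized as follows. In Section \ref{s-str}, we recall the structure of $L$ and $Q$ and derive a second variation formula. Section \ref{s-down} contains the proof of Theorem \ref{down}. Theorem \ref{up} is proved in Section \ref{s-even} for even $N<\frac n2$, in Section \ref{s-crit} for $N=\frac n2$, and in Sections \ref{s-plug}--\ref{s-odd} for odd $N<\frac n2$. Section \ref{s-com} lists open problems. We may assume throughout that $M$ is connected.

\section{The structure of $L$ and $Q$}\label{s-str}

We use the following known facts.

(A) $L$ is formally self-adjoint. Every term of $Q$ and of $L-(-\Delta)^N$ can be written so that it contains $\Ric$ or one of its covariant derivatives (\cite{FG1}, Proposition 3.5, together with \cite{J2}).

(B) Let $r^{-2}(dr^2+g_r)$ be the Poincar\'e-Einstein metric of $g$. Put $v(r)=vol(g_r)/vol(g)$ and $\sqrt{v(r)}=\sum w_{2a}r^{2a}$. Then, for $2a\le n$,
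\begin{equation}\label{rec}
Q_{2a}=\mathcal Q_{2a}+(-1)^a2^{2a}a!(a-1)!\,w_{2a},
\end{equation}
where $\mathcal Q_{2a}$ is a linear combination of terms $P_{2j_1}\cdots P_{2j_s}(Q_{2b})$ with $s\ge1$ and $j_1+\dots+j_s+b=a$. This is Conjecture 9.2 of \cite{J1}, proved in \cite{J3} and \cite{FG2}.

(C) If $\Ric=-(n-1)\lambda g$, then \cite{FG1}
\begin{equation}\label{ein}
L=\prod_{j=1}^N\Big(-\Delta-\lambda\big(\tfrac n2+j-1\big)\big(\tfrac n2-j\big)\Big),\qquad Q_n=(-\lambda)^{n/2}(n-1)! .
\end{equation}

(D) On $S^q\times X^p$ with $q\ge1$ and $\Ric_X=-(p-1)g_X$, the operator $L$ acts on functions on $X$ by
\begin{equation}\label{spec}
\prod_{j=0}^{N-1}\big(-\Delta_X-(\alpha+2j)(p-1-\alpha-2j)\big).
\end{equation}
Moreover, $Q_n=\prod_{j=1}^{n/2-1}(n-2j)\prod_{j=0}^{n/2-1}(2j+1-p)$. For hyperbolic $X$, see \cite{J1}, Section 10. The formulas hold for all such $X$, since the Poincar\'e-Einstein metric has the same form \cite{GoL}.

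\begin{lemm}\label{density}
There is a natural quadratic expression
$$
e(\omega)=|\nabla^{N-1}\omega|^2+\sum_{i,j\le N-1}A_{ij}(\nabla^i\omega,\nabla^j\omega)
$$
in $1$-forms $\omega$, where $A_{ij}$ is a curvature quantity of order $2N-2-i-j$ which vanishes for flat metrics, with the following properties. For compactly supported $u$,
\begin{equation}\label{form}
\int uLu=\int e(du)+\alpha Qu^2 .
\end{equation}
For Ricci-flat metrics and all compactly supported $\omega$,
$\int e(\omega)=\int\langle\omega,(\nabla^*\nabla)^{N-1}\omega\rangle$.
\end{lemm}

\begin{proof}
The operator $T=L-(-\Delta)^N-\alpha Q$ is self-adjoint and annihilates constants. Partial integration gives $\int uTu=\int uX(u)+B(du,du)$. Here $X$ is a vector field, and by (A) the coefficients of $B$ vanish for Ricci-flat metrics. Since $T^*1=0$, the field $X$ is divergence-free, and the first term integrates to zero. Next,
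$\int u(-\Delta)^Nu=\int\langle du,(\nabla^*\nabla+\Ric)^{N-1}du\rangle$.
We replace $du$ by $\omega$ in both expressions and distribute the derivatives by partial integration.
\end{proof}

For a Ricci-flat metric, let $\Delta_E=\nabla^*\nabla-2\mathring R$ be the Lichnerowicz Laplacian on symmetric $2$-tensors.

\begin{lemm}\label{second}
Let $g$ be Ricci-flat. Let $h$ be trace-free and divergence-free with $\Delta_Eh=\lambda h$. Then
$$
Q(g+\delta h)=\delta^2\big(-c_N\lambda^N|h|^2+\Delta F\big)+O(\delta^3).
$$
Here $c_N>0$ depends only on $n$ and $N$, and $F$ is a quadratic differential expression in $h$.
\end{lemm}

\begin{proof}
We write the family $g_r$ of $g+\delta h$ as $g_\rho$ with $\rho=-r^2/2$. The Einstein equations (\cite{FG1}, Chapter 3) contain the equations
\begin{gather*}
\rho g''-\rho g'g^{-1}g'+\tfrac12\rho(\tr g')g'-(\tfrac n2-1)g'-\tfrac12(\tr g')g+\Ric(g_\rho)=0,\\
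(\log v)''=-\tfrac14|g'|^2 .
\end{gather*}
The linearization of $\Ric$ maps $h$ to $\frac\lambda2h$. Hence $g_\rho=g+\delta\varphi(\rho)h+O(\delta^2)$ through order $\rho^{N-1}$, where
$$
\rho\varphi''-(\tfrac n2-1)\varphi'+\tfrac\lambda2\varphi=0,\qquad\varphi(0)=1 .
$$
The coefficient of $\rho^j$ in $\varphi$ is $b_j\lambda^j$, where $2j(\frac n2-j)b_j=b_{j-1}$. Thus $b_j>0$ for $j\le N-1$. Since $(\log v)'(0)=\mathsf J=O(\delta^2)$, all coefficients of $\log v$ up to $\rho^N$ are $O(\delta^2)$. That of $\rho^N$ equals
$$
-\frac{\delta^2\lambda^N|h|^2}{4N(N-1)}\sum_{j=1}^{N-1}j(N-j)b_jb_{N-j}+O(\delta^3).
$$
Up to $O(\delta^4)$, the quantity $(-1)^Nw_{2N}$ is $2^{-N-1}$ times this coefficient. By \eqref{rec} and induction, $Q_{2a}=O(\delta^2)$ for $a\le N$. By (A), $P_{2j}=\Delta^j+O(\delta)$. Hence $\mathcal Q_{2N}=\delta^2\Delta F+O(\delta^3)$, and \eqref{rec} completes the proof.
\end{proof}

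\section{Decreasing the $Q$-curvature}\label{s-down}

In this section we prove Theorem \ref{down}. We cover $M$ by finitely many small charts. On the closure of the $l$-th chart we choose a function $\phi_l$ without critical points. After multiplying these functions by constants, the ranges of the $|d\phi_l|$ are pairwise disjoint. Next we choose symmetric tensors $A_l$, supported in the charts, such that
$$
\tr A_l=0,\qquad A_l(\nabla\phi_l,\cdot)=0,\qquad \frac{c_N}2\sum_l|d\phi_l|^{2N}|A_l|^2=1 .
$$
For a smooth function $W>0$ and large $\nu$, let
$$
g_\nu=g+\nu^{-N}\sqrt W\sum_lA_l\cos(\nu\phi_l).
$$
We fix $p>n$ and write $H^{s,p}$ for the Sobolev spaces.

\begin{lemm}\label{corrug}
As $\nu\to\infty$, we have $Q(g_\nu)\to Q(g)-W$ in $H^{-N,p}$. Moreover, $L(g_\nu)\to L(g)-\alpha W$ in the norm of operators $H^{N,p}\to H^{-N,p}$. If $W$ depends smoothly on finitely many parameters, then the convergence is locally $C^1$ in the parameters.
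\end{lemm}

\begin{proof}
We call a function \emph{oscillatory of order $k$} if it is a finite sum of terms $\nu^iae^{\sqrt{-1}\nu\phi}$ with $i\le k$ and $d\phi\ne0$ on the support of $a$. Partial integration shows that its integral against $w$ is $O(\nu^{k-j})\|w\|_{H^{j,1}}$.

We expand in $h=g_\nu-g$, using $\partial^ih=O(\nu^{i-N})$. The ratio of the volume forms tends to $1$ in $C^N$ and can be ignored. The principal symbol of the linearization of $Q$ is a multiple of $|\xi|^{2N-2}(|\xi|^2\tr A-A(\xi,\xi))$. Hence the linear part of $Q(g_\nu)$ is oscillatory of order $N-1$.

Up to $O(\nu^{-1})$, the quadratic part consists of the terms in which $2N$ derivatives fall on the cosines. These have the phases $\pm\phi_l\pm\phi_m$, and they are oscillatory of order $0$ unless the phase vanishes. The non-oscillatory terms are the same as for a plane wave in flat space. By Lemma \ref{second} with $\lambda=|d\phi_l|^2$, their sum is $-W$. The remaining terms are $O(\nu^{-N})$. This proves the first claim. Since $\|uw\|_{H^{N,1}}\le C\|u\|_{H^{N,p}}\|w\|_{H^{N,p'}}$, it also takes care of the term $\alpha Quw$ in the polarization of \eqref{form}.

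In coordinates, the other terms have the form $a\,\partial^iu\,\partial^jw$ with $1\le i,j\le N$, where $a$ contains $2N-i-j$ derivatives of the metric. The part of $a$ which is at least quadratic in $h$ is $O(\nu^{-2})$. The linear part is oscillatory of order $N-i-j$. We may integrate by parts $N-\max(i,j)$ times, which gives the bound $O(\nu^{-\min(i,j)})$. The derivatives with respect to parameters have the same structure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{down}]
Let $W_0=Q(g)-f>0$, and let $\mathcal K$ be the kernel of the self-adjoint elliptic operator $\mathcal A=L(g)-\alpha Q(g)-2Nf$. For small $\psi\in\mathcal K$, we form $g_\nu$ with $W=W_0+\psi$. For small $v\in H^{N,p}\cap\mathcal K^\perp$, we define
$$
\Phi_\nu(v,\psi)=\begin{cases}L(g_\nu)(1+v)-\alpha f(1+v)^{\frac{n+2N}{n-2N}}&\text{if }\alpha>0,\\ L(g_\nu)v+Q(g_\nu)-fe^{nv}&\text{if }\alpha=0.\end{cases}
$$
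By Lemma \ref{corrug}, these maps into $H^{-N,p}$ converge in $C^1$ near $(0,0)$ to a map $\Phi$ with $\Phi(0,0)=0$. The differential of $\Phi$ at $(0,0)$ is $\mathcal Av-\alpha\psi$ in the first case and $\mathcal Av-\psi$ in the second. It is an isomorphism. By the contraction principle, $\Phi_\nu$ has a small zero for large $\nu$. Elliptic regularity shows that $v$ is smooth. By \eqref{law}, a metric conformal to $g_\nu$ has $Q$-curvature $f$.
\end{proof}

\section{Even $N$ in the subcritical case}\label{s-even}

Let $N<\frac n2$ be even. Let $S=\mathbb C\setminus\{0,1\}$ carry its complete hyperbolic metric.

\begin{lemm}\label{cusp}
For $0<\eps<\frac14$ there is a non-zero $F\in C_c^\infty(S)$ with $(\Delta+\eps)^jF\ge0$ for $0\le j\le N$.
\end{lemm}

\begin{proof}
Each of the three cusps has the form $dt^2+e^{-2t}d\theta^2$ with $t\ge0$. On functions of $t$ we have
$$
\Delta+\eps=(D+a)(D+b),\qquad D=-\partial_t,\quad 0<a<b .
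$$
Let $\chi\ge0$ be smooth, equal to $1$ for $t\le0$ and to $0$ for $t\ge1$. Put
$$
F_0(t)=\int_0^\infty s^{2N-1}e^{-as}\chi(t+s)\,ds .
$$
By partial integration, $(D+a)^iF_0\ge0$ for $0\le i\le2N$. As $t\to-\infty$, the function $F_0$ tends to a positive constant and all its derivatives tend to zero. Hence we can make $F_0$ constant for very negative $t$ without violating these inequalities. After a translation it is constant for $t\le1$. We use this function in all three cusps and extend it by the constant. Since $D+b=(D+a)+(b-a)$, the claim follows.
\end{proof}

Let $m=\lfloor n/2\rfloor$. The $m$-fold product $X=S\times\dots\times S$ is Einstein. We consider $X$ if $n$ is even, and $S^1\times X$ if $n$ is odd. By \eqref{ein} and \eqref{spec}, after rescaling, $L$ acts on functions on $X$ by
$$
\prod_{j=1}^N(\Delta_X+a_j)\qquad\text{with all }a_j>0 .
$$
Here we used that $N$ is even and that $2N<n$. We take $F$ from Lemma \ref{cusp} with $m\eps<\min a_j$, and we set $u_0=F(x_1)\cdots F(x_m)$. The multinomial theorem gives $(\Delta_X+m\eps)^ju_0\ge0$ for $j\le N$. Hence
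$$
Lu_0\ge\prod_j(a_j-m\eps)\,u_0\ge0 .
$$

Since $X$ is an open subset of $\R^{2m}$, a compact neighbourhood of the support of $u_0$ embeds into $\R^n$, and hence into $M$. We extend the metric arbitrarily to $M$, and we extend $u_0$ by zero. Then $Lu_0\ge0$ on $M$, and $Lu_0>0$ on some closed ball $B$.

Let $\psi$ be a Morse function on $M$. After a diffeomorphism, all its critical points lie in the interior of $B$. Since $N$ is even,
$$
Le^{\lambda\psi}=\big(\lambda^{2N}|d\psi|^{2N}+O(\lambda^{2N-1})\big)e^{\lambda\psi}>0
$$
outside $B$ for large $\lambda$. For large $C$, the function $u=Cu_0+e^{\lambda\psi}$ satisfies $u>0$ and $Lu>0$ on $M$. By \eqref{law}, this proves Theorem \ref{up} for even $N<\frac n2$. \qed

\section{The critical case}\label{s-crit}

Let $n=2N\ge6$.

\begin{prop}\label{total}
$M$ carries a metric with $\int_MQ>0$.
\end{prop}

\begin{proof}
\emph{Let $N$ be odd.} The $Q$-curvature of a product of surfaces of constant curvatures $\kappa_1,\dots,\kappa_N$ is a symmetric homogeneous polynomial $q(\kappa)$ of degree $N$. Suppose that $q$ vanishes for $\kappa_N=0$. Then $q=c\,\kappa_1\cdots\kappa_N$. For $\kappa_i=1-n$, formula \eqref{ein} gives $c=(n-2)!/(n-1)^{N-1}$. For $\kappa=(1,3-n,\dots,3-n)$, fact (D) gives $c=(n-2)!/(n-3)^{N-1}$. This is a contradiction.

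Thus $q(\kappa_1,\dots,\kappa_{N-1},0)$ is a non-zero polynomial of odd degree, and so it takes positive values. Hence there is a product $X$ of $N-1$ closed orientable surfaces and a circle such that $X\times\R$ has constant $Q>0$. The manifold $X$ embeds as a hypersurface into $\R^n$, and hence into $M$. We choose a metric on $M$ which is the product metric near $X$, and we insert a neck $X\times[0,\ell]$. The total $Q$-curvature tends to $+\infty$ with $\ell$.

\emph{Let $N\ge4$ be even.} There is a handlebody $H\subset\R^3$ with a diffeomorphism $\phi$ whose restriction to $\partial H$ represents a pseudo-Anosov class \cite{FL}. By Thurston's theorem \cite{Ot}, $\partial H\times\R$ has a hyperbolic metric which is invariant under $(x,t)\mapsto(\phi(x),t+1)$.

Let $V^{n-3}$ be a product of a closed orientable hyperbolic $3$-manifold and closed orientable hyperbolic surfaces, scaled so that $\Ric_V=-2g_V$. The $3$-manifold embeds into $\R^5$ with trivial normal bundle \cite{Hir}. Therefore $\R^3\times V$ embeds into $\R^n$, and $H\times V$ embeds into $M$. By \eqref{ein}, the Einstein manifold $(\partial H\times\R)\times V$ has constant $Q>0$.

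We choose a metric on $M$ which agrees with this one near $\partial H\times V$, with $t$ increasing into $H\times V$. We cut $M$ along this hypersurface and insert $\partial H\times[0,\ell]\times V$ with $\ell\in\mathbb N$. The piece $H\times V$ is reglued isometrically by means of $\phi^\ell$. Since $\phi$ extends over $H$, the result is diffeomorphic to $M$. Again the total $Q$-curvature tends to $+\infty$.
\end{proof}

Chen, Kao and Lien \cite{CKL} proved that the metrics on $M$ for which $\ker P_n$ consists of the constants are $C^\infty$-dense. This is the case of degree zero of their theorem on strong regularity, and it is used only here. Thus we may assume that $\int Q>0$ and $\ker L=\R$. Then there is $v$ such that $Q+Lv$ is a positive constant. By \eqref{law}, this proves Theorem \ref{up} for $N=\frac n2$. \qed

\section{Perturbed Schwarzschild metrics}\label{s-plug}

From now on, $N\ge3$ is odd and $n>2N$. Let $c\in\{n-1,n-2\}$, so that $c\ge2N-1$. On $Y_c=\R^2\times S^{c-1}$ we consider the Schwarzschild metric
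$$
g_S=f\,d\tau^2+f^{-1}dr^2+r^2g_{S^{c-1}},\qquad f=1-r^{2-c},\quad r\ge1,
$$
where $\tau$ has period $4\pi/(c-2)$. It is complete and Ricci-flat. It differs from the flat metric $g_0$ of $S^1\times\R^c$ by $O(r^{2-c})$, and each derivative gains a factor $r^{-1}$.

Let $\Gamma$ be a point if $c=n-1$, and a circle of arbitrary length if $c=n-2$. No constant will depend on this length. For $1$-forms on a subset $A$ of the $n$-manifold $Y_c\times\Gamma$, we set
$$
[\omega]_A^2=\sum_{i=0}^{N-1}\int_Ar^{2i+2-2N}|\nabla^i\omega|^2 .
$$

\begin{lemm}\label{schw}
(i) On $(Y_c,g_S)$ there is a non-zero trace-free and divergence-free tensor $h$ with $\Delta_Eh=\lambda h$ and $\lambda<0$. It decays exponentially, together with all its derivatives.

(ii) For compactly supported $\omega$ on $Y_c\times\Gamma$, we have $[\omega]^2\le C\int e(\omega)$.
\end{lemm}

\begin{proof}
(i) Let $m=c-1\ge4$, and let $\Pi=f\,d\tau^2+f^{-1}dr^2$. Then
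$$
|\nabla\Pi|^2=2mf/r^2,\qquad\langle\mathring R\Pi,\Pi\rangle=-f''=m(m-1)r^{-m-1}.
$$
For $k=\varphi(r)\big(\Pi-\frac2{m+2}g_S\big)$, it follows that $\int\langle\Delta_Ek,k\rangle$ is a positive multiple of
$$
\int_1^\infty\Big(\frac{f\varphi'^2}{m+2}+(r^{-2}-mr^{-m-1})\varphi^2\Big)r^m\,dr .
$$
For $\varphi=r^{1-m}$ this equals $\frac{5-2m}{2(m-1)(m+2)}<0$. The curvature decays, so the essential spectrum of $\Delta_E$ lies in $[0,\infty)$. Hence there is a negative eigenvalue, and its eigentensor $h$ decays exponentially. The trace and the divergence of $h$ are eigensections of $\nabla^*\nabla$ with the same eigenvalue. Therefore they vanish.

(ii) For $0<b<c-2$,
$$
-\Delta r^{-b}=b(c-2-b)r^{-b-2}+b^2r^{-b-c}.
$$
For a compactly supported tensor $T$,
$$
\int r^{-b}\langle\nabla^*\nabla T,T\rangle=\int r^{-b}|\nabla T|^2-\tfrac12\Delta(r^{-b})|T|^2 .
$$
The Cauchy-Schwarz inequality gives $\int r^{-b-2}|T|^2\le C\int r^{2-b}|\nabla^*\nabla T|^2$. We apply this for $b=2,6,\dots,2N-4$. By Lemma \ref{density},
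$$
\int r^{2-2N}|\omega|^2\le C\int|(\nabla^*\nabla)^{(N-1)/2}\omega|^2=C\int e(\omega).
$$
The derivatives of $\omega$ are bounded by interior elliptic estimates on balls of radius comparable to $r$, taken on local coverings which unwrap the circles.
\end{proof}

The following estimate is the source of positivity. No boundary conditions are imposed in it.

\begin{prop}\label{plug}
There are constants $R_0,\kappa>0$ and a metric on $Y_c$, equal to $g_0$ for $r\ge R_0$, with the following property. For each $\eta>0$ there is $R_1>2R_0$ such that
\begin{equation}\label{plug-est}
\int_Te(du)+\alpha Qu^2\ \ge\ \kappa\Big(\int_T|\nabla^Nu|^2+\|u\|^2_{H^N(K)}\Big)-\eta\,[du]_T^2
\end{equation}
for all $u\in C^\infty(T)$. Here $T=\{r\le R_1\}\times\Gamma$ and $K=\{r\le2R_0\}\times\Gamma$. The inequality persists for all metrics on $T$ which are sufficiently $C^{2N}$-close to the product metric, where the required closeness depends on $R_1$.
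\end{prop}

\begin{proof}
By Lemma \ref{second}, and since $\lambda^N<0$, the metric $g_S+\delta h$ satisfies
\begin{equation}\label{gain}
\int_{Y_c}Q\ge q\delta^2,\qquad |Q|\le C\delta^2r^{-c-2}
\end{equation}
for small $\delta$ and some $q>0$. Here $Q$ refers to the product with $\Gamma$. We interpolate between this metric and $g_0$ on $R_0/2\le r\le R_0$. This changes $Q$ by $O(R_0^{4-2N})r^{-c-2}$. So \eqref{gain} persists, with other constants, if $R_0$ is large in terms of $\delta$.

The $i$-th derivatives of the new metric differ from those of $g_S$ by $O(\delta+R_0^{2-c})r^{-i}$. Hence Lemma \ref{schw}(ii) persists as well:
\begin{equation}\label{hardy}
\int e(\omega)\ge\kappa_0[\omega]^2
\end{equation}
for compactly supported $\omega$, with $\kappa_0$ independent of $\delta$ and $R_0$.

On each slice $Y_c\times\{s\}$, let $\bar u(s)$ be the mean of $u$ over $\{r\le2\}$. Then
$$
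\int_{r\le R_0}r^{-c-2}(u-\bar u)^2\le C\int_{r\le R_0}r^{2-2N}|du|^2
$$
with $C$ independent of $R_0$. For the deviation of $u$ from its means over the level sets of $r$, this is Poincar\'e's inequality on these sets. For the means, it follows by radial integration, since $\int_1^rt^{2N-1-c}dt\le r$. We expand $u^2$ around $\bar u$ and use \eqref{gain}. This gives
\begin{equation}\label{pot}
\int_T\alpha Qu^2\ge\tfrac12\alpha q\delta^2\int_\Gamma\bar u^2-C\delta^2[du]_K^2 .
\end{equation}
We now fix $\delta$ so that $C\delta^2\le\kappa_0/2$, and then we fix $R_0$.

Let $R_1=2^{J+1}R_0$. Among the $J$ dyadic annuli between $2R_0$ and $R_1$ there is one, say $A=\{r_1\le r\le2r_1\}$, with $[du]_A^2\le J^{-1}[du]_T^2$. We cut off the form $du$ in $A$ and apply \eqref{hardy}. It follows that
$$
\int_{r\le r_1}e(du)\ge\kappa_0[du]^2_{\{r\le r_1\}}-CJ^{-1}[du]_T^2 .
$$
For $r\ge r_1$ we have $e(du)=|\nabla^Nu|^2$. We add \eqref{pot}. Since $\bar u$ and $[du]_K$ control the norm of $H^N(K)$, we obtain \eqref{plug-est} for large $J$.

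Finally, by Poincar\'e's inequality, the expression in parentheses in \eqref{plug-est} bounds $\|u\|^2_{H^N(T)}$ up to a constant which depends on $R_1$. After halving $\kappa$, this proves the last assertion.
\end{proof}

We call the piece $T$ a \emph{plug}. It can replace the flat piece $S^1\times\{|x|\le R_1\}\times\Gamma$. Topologically, this is a surgery which contracts the circle $S^1$.

\section{Failure of the maximum principle on spheres}\label{s-sphere}

The aim of this section is the following result.

\begin{thm}\label{sphere}
There are a metric on $S^n$ and a smooth function $u_0\ge0$ such that $u_0$ has a zero and $Lu_0>0$ everywhere.
\end{thm}

We start with two lemmas. For a domain $\Omega$ in Euclidean space, let $G_\Omega$ be the inverse of $(-\Delta)^N$ on $H_0^N(\Omega)$.

\begin{lemm}\label{domain}
There are a bounded Lipschitz domain $\Omega\subset\R^{n-2}$ with connected complement and a non-negative $f\in C_c^\infty(\Omega)$ such that $G_\Omega f$ is negative somewhere.
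\end{lemm}

\begin{proof}
Let $B$ be the unit ball in $\R^{2N-2}$. In this dimension, the only elements of $H^{-N}$ supported at $0$ are the multiples of the Dirac measure. Hence
$$
H_0^N(B\setminus0)=\{u\in H_0^N(B):u(0)=0\}.
$$
It follows that $G_{B\setminus0}f_0$ vanishes at $0$ and differs from $G_Bf_0$ by a multiple of $G_B(\cdot,0)$. The latter function is radial, and it is $C^1$, since its singularity is $|x|^2\log|x|$.

There is a non-negative $f_0\in C_c^\infty(B\setminus0)$ with $\nabla G_Bf_0(0)\ne0$. Otherwise, by linearity and density, all functions in $C^\infty_c(B)$ would have a critical point at $0$. For this $f_0$, the function $G_{B\setminus0}f_0$ changes sign. Solutions converge in $H^N$ under exhaustion of the domain. So $G_Af_0$ changes sign for an annulus $A=\{s<|x|<1\}$ with small $s$.

On $A\times\R^{n-2N}$ we consider $f=f_0(x)\chi(ay)$ with a cut-off function $\chi\ge0$. The Fourier transform in $y$ shows that the solution, as a function of $(x,ay)$, converges in $L^2$ to $G_Af_0\otimes\chi$ as $a\to0$. Thus it changes sign for small $a$. By exhaustion, the same is true on $\Omega=A\times B'$ for a large ball $B'\subset\R^{n-2N}$. The complement of $\Omega$ is connected.
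\end{proof}

\begin{lemm}\label{obstacle}
If $L$ is positive definite on a closed manifold, then there is a smooth $u>0$ with $Lu>0$.
\end{lemm}

\begin{proof}
Let $w$ minimize $\int wLw$ among all $w\in H^N$ with $w\ge1$. Then $\mu=Lw$ is a non-negative measure. The Green function $G(x,y)$ of $L$ is continuous off the diagonal, and at the diagonal it is asymptotic to a positive multiple of $d(x,y)^{2N-n}$. Averaging $w=G\mu$ over small balls shows that $G\mu\ge1$ at every point. Let $f_j>0$ be smooth functions which converge weakly to $\mu$. Since $G$ is lower semicontinuous, $\liminf_j\min Gf_j\ge1$. We take $u=Gf_j$ for large $j$.
\end{proof}

\begin{prop}\label{green}
There is a metric on $S^n$ for which $L$ is positive definite and $L^{-1}f$ is negative somewhere for some smooth $f\ge0$.
\end{prop}

\begin{proof}
\emph{Step 1. The metric.} We choose a metric $b$ on $S^{n-2}$ which contains disjoint flat copies of a neighbourhood of $\overline\Omega$ and of the ball $\{|x|\le2\}$. Here $\Omega$ is as in Lemma \ref{domain}. Let $B=\{|x|<1\}$, and let $t=1-|x|$. The set $U=S^{n-2}\setminus(\overline\Omega\cup\overline B)$ is a connected Lipschitz domain. On $S^{n-2}\times S^1_\tau\times S^1_\theta$ we consider the metric
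\begin{equation}\label{collapsed}
\eps^{-2}b+d\tau^2+\varphi^2d\theta^2 .
\end{equation}
The period of $\tau$ is that of $Y_{n-2}$. The period of $\theta$ is $C_0\ell$, with a constant $C_0$ which depends only on $(U,b)$. The function $\varphi$ equals $1$ outside $B$. On $B$ it is a function of $t$ such that
\begin{gather*}
\varphi=1\ \text{ for }t\le t_0,\qquad\varphi=\varphi_0\ \text{ for }t\ge\tfrac12,\\
|t^j\partial_t^j\log\varphi|\le\eta\quad(1\le j\le2N).
\end{gather*}
For given $\varphi_0$ and $\eta$, such a function exists if $t_0$ is small. The parameters are chosen in the following order: $\eta$ small, $R_1$ as in Proposition \ref{plug} for both values of $c$, $\ell$ large, $\varphi_0$ small, $t_0$ small, and $\eps$ small. Constants $C$ without arguments do not depend on these parameters.

For suitable $C_0$ and small $\eps$, the manifold $(U,\eps^{-2}b)\times S^1_\theta$ contains a closed curve $Z$ with the following properties.
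\begin{itemize}
\item $Z$ is homotopic to the factor $S^1_\theta$.
\item $Z$ has an embedded tube of radius $\ell$, with Fermi coordinates in which the metric has bounded geometry at scale $\ell$.
\item Every point has distance at most $C\ell$ from $Z$.
\end{itemize}
To construct $Z$, we take a maximal separated set in $U$, with spacing and distance to $\partial U$ equal to large multiples of $\ell$. Neighbouring points form a connected graph of bounded valence. We walk around a spanning tree and insert one turn around $S^1_\theta$. Each edge of this closed path comes close to a bounded number of other edges. Since $n-1>3$, we can displace the edges one after the other so that non-adjacent ones keep a definite distance and adjacent ones form a definite angle. Finally we round the corners.

We now insert two plugs. The first one, $T_1$, has $c=n-2$ and $\Gamma=Z$. It replaces the product of $S^1_\tau$ and the tube of radius $R_1$ around $Z$. We interpolate between the metric of the plug and \eqref{collapsed} in $R_0\le r\le2R_0$. For large $\ell$ and small $\eps$, the metric on $T_1$ is as close to the product metric as we wish.

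The second plug, $T_2$, has $c=n-1$. It is scaled so that its circle has the length $\varphi_0C_0\ell$ of $S^1_\theta$ over $x=0$. It replaces the product of $S^1_\theta$ and a small flat ball in $B\times S^1_\tau$ centred over $x=0$. There is room for it if $\varphi_0$ is small.

The resulting manifold $\Sigma$ is diffeomorphic to $S^n$. In fact, $Z$ is isotopic to $\{pt\}\times S^1_\theta$ in $U\times S^1_\theta$. So the first surgery produces $S^{n-1}\times S^1_\theta$. The second one is the surgery along the circle factor.

\emph{Step 2. Positivity.} Let $K_1\subset T_1$ and $K_2\subset T_2$ be the sets $K$ of Proposition \ref{plug}. For $u\in C^\infty(\Sigma)$, we put
$$
\E=\int_\Sigma|\nabla^Nu|^2+\|u\|^2_{H^N(K_1)}+\|u\|^2_{H^N(K_2)} .
$$
The norms on $T_2$ are those of the unscaled plug, multiplied by the factor by which $\int|\nabla^Nu|^2$ scales. We cut off $u$ inside $K_1$ and $K_2$ and extend by zero. This gives a function $\tilde u$ on the manifold \eqref{collapsed}, with $\int|\nabla^N\tilde u|^2\le C\E$. Let $\U$ be the part of that manifold which lies over $U$.

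The metric is flat over $\Omega$. Its curvature is $O(\eps^2)$ on $\U$, and it is $O(\eta\eps^2t^{-2})$ where $\varphi$ varies, with corresponding bounds for the derivatives. Hence \eqref{form} and \eqref{plug-est} yield, with $\kappa\le1$,
\begin{multline}\label{assembly}
\int uLu\ge\kappa\E-\eta[du]^2_{T_1}-\eta[du]^2_{T_2}\\
-C\eta\sum_{j=0}^N\int_{t_0\le t\le1/2}(t/\eps)^{2j-2N}|\nabla^j\tilde u|^2-C\eps\|\tilde u\|^2_{H^N(\U)} .
\end{multline}

We first estimate the terms on $\U$. Let $c=n-2$. Let $A_j(r)$ be the $L^2$-norm of $\nabla^j\tilde u$ at distance $r\le\ell$ from $Z$, with respect to the measure of $S^1_\tau\times S^{c-1}\times Z$. Then $|A_j'|\le A_{j+1}$ and $\int r^{c-1}A_N^2\,dr\le C\E$. We set
$$
X_i=\ell^{2i-c}\int_\U|\nabla^i\tilde u|^2 .
$$
Repeated integration, starting from a radius in $[\ell/2,\ell]$ over which we average, gives
\begin{equation}\label{taylor}
A_j(r)\le C\ell^{-j}\sum_{i=j}^{N-1}X_i^{1/2}+C\int_r^\ell s^{N-j-1}A_N(s)\,ds,\qquad 1\le j<N .
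\end{equation}
Now $\tilde u$ vanishes for $r\le1$, and $\int_1^\ell s^{2N-1-c}ds\le\ell$. Thus integration of $A_1$ yields
$$
A_0(r)^2\le C\ell\E+C\sum_{i=1}^{N-1}X_i .
$$
Since $Z$ is $C\ell$-dense, Poincar\'e's inequality shows that $X_0$ satisfies the same bound. Interpolation at scale $\ell$ gives $X_i\le\vartheta X_0+C(\vartheta)X_N$ for $0<i<N$ and every $\vartheta>0$. (For both inequalities we unwrap the circle $S^1_\tau$.) Since $X_N\le C\ell\E$, it follows that
\begin{equation}\label{onU}
X_i\le C\ell\E\quad(0\le i\le N),\qquad\text{and so}\qquad\|\tilde u\|^2_{H^N(\U)}\le C(\ell)\E .
\end{equation}
We return to \eqref{taylor}. For $j\ge1$ we have $c+2j-2N>0$, so the one-dimensional Hardy inequality applies to the integral term. Hence
$$
[du]_{T_1}^2\le C\E+C(R_1)\ell^{-2}\sum_iX_i\le C\E+C(R_1)\ell^{-1}\E .
$$
This is at most $C\E$ for large $\ell$.

Next we estimate the terms over $B$. We multiply $\tilde u$ by a cut-off function which equals $1$ on $B$ and vanishes for $t\le-t_0$. Hardy's inequality in the variable $t+t_0$ holds uniformly for the volume factor $\varphi$, since $|t\partial_t\log\varphi|\le\eta$. Hardy's inequality at $x=0$ holds for the weights $|x|^{2j-2N}$ with $j\ge1$, since $n-2>2N-2$. We apply both repeatedly to the norms of the covariant derivatives. This gives
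\begin{multline*}
\sum_{j=0}^N\int_B\Big(\frac{t+t_0}\eps\Big)^{2j-2N}|\nabla^j\tilde u|^2+\sum_{j=1}^N\int_B\Big(\frac{|x|}\eps\Big)^{2j-2N}|\nabla^j\tilde u|^2\\
\le C\E+C(t_0)\eps^2\|\tilde u\|^2_{H^N(\U)},
\end{multline*}
where the integrals include the two circles. By \eqref{onU}, the right-hand side is at most $C\E$ for small $\eps$. The first sum bounds the sum in \eqref{assembly}. On $T_2\setminus K_2$, the distance to the centre of the plug is at least $|x|/\eps$. So the second sum, together with $\E$, bounds $[du]^2_{T_2}$.

Altogether, \eqref{assembly} gives
\begin{equation}\label{coercive}
\int uLu\ge\big(\kappa-C\eta-C(\ell)\eps\big)\E\ge\tfrac\kappa2\E .
\end{equation}
Thus $L$ is positive definite.

\emph{Step 3. The sign of $L^{-1}$.} We fix all parameters except $\eps$, and we multiply the metric by $\eps^2$. We divide all integrals by the volume of the torus fibre over $U$. Let $f$ be as in Lemma \ref{domain}, regarded as a function on $\Sigma$, and let $u_\eps=L^{-1}f$. By \eqref{onU} and \eqref{coercive},
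$$
\int|\nabla^N\tilde u_\eps|^2+\eps^{-2N}\int_\U\tilde u_\eps^2\le C(\ell)\int fu_\eps .
$$
Let $\psi_\eps$ be the mean of $\tilde u_\eps$ over the torus fibres. By Poincar\'e's inequality, $\psi_\eps$ is bounded in $H^N(S^{n-2}\setminus\overline B)$. Moreover, $\psi_\eps\to0$ in $L^2(U)$, and $(-\Delta)^N\psi_\eps=f$ on $\Omega$. Every weak limit vanishes on $U$ and hence equals $G_\Omega f$ on $\Omega$. Therefore $u_\eps$ is negative somewhere for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
We take the metric and the function $f$ of Proposition \ref{green}, and the function $u$ of Lemma \ref{obstacle}. There is $s>0$ such that $u_0=u+sL^{-1}f$ has minimum zero. Then $Lu_0=Lu+sf>0$.
\end{proof}

\section{Odd $N$ in the subcritical case}\label{s-odd}

We first turn the zero of $u_0$ into an asymptotically flat end whose mass term has the negative sign.

\begin{prop}\label{bubble}
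There are a metric $\hat g$ on $\R^n$, Euclidean outside a compact set, and a smooth function $V>0$ such that $L(\hat g)V>0$ and
$$
V=1-a|x|^{2N-n}+O(|x|^{2N-n-2}),\qquad a>0 .
$$
Each derivative of the remainder gains a factor $|x|^{-1}$.
\end{prop}

\begin{proof}
Let $g$ and $u_0$ be as in Theorem \ref{sphere}, and let $y$ be normal coordinates at a zero $p$ of $u_0$. Then $L(g)$ differs from the Euclidean $(-\Delta)^N$ by terms $O(|y|^{j+2-2N})\partial^j$ with $j\le2N$. In Euclidean space,
$$
(-\Delta)^N|y|^3=(-1)^N\prod_{j=0}^{N-1}(3-2j)(n+1-2j)\,|y|^{3-2N}.
$$
The coefficient is positive, since exactly $N-2$ of the factors are negative. We add to $u_0$ a small multiple of a function which is positive away from $p$ and equals $|y|^2+|y|^3$ near $p$. The result $u_1$ satisfies $u_1>0$ and $Lu_1>0$ away from $p$. Near $p$, it satisfies
$$
u_1\ge\beta|y|^2,\qquad Lu_1\ge\beta|y|^{3-2N}
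$$
for some $0<\beta<1$.

For small $s$, let $g_s$ be Euclidean for $|y|\le s$ and equal to $g$ for $|y|\ge2s$, with the usual interpolation in between. Let $\chi$ be a fixed cut-off function near $p$, and put
$$
u=u_1+s^2\chi\cdot\big(|y/s|^{2N-n}-\beta/2\big).
$$
Then $u>0$ for small $s$. The function $(L(g_s)-L(g))u_1$ is supported in $|y|\le2s$ and is $O(|y|^{4-2N})$. The operator $L(g_s)$ annihilates the second summand of $u$ for $0<|y|<s$. For $|y|\ge s$, it maps this summand to $O(s^{n-2N+2}|y|^{2-n}+s^2)$. All these errors are $O(s)|y|^{3-2N}$. Hence $L(g_s)u>0$ on $S^n\setminus p$ for small $s$.

We identify $S^n\setminus p$ with $\R^n$ so that $x=y/|y|^2$ near $p$. Let $\hat g$ be a metric conformal to $g_s$ which is Euclidean for large $|x|$. By conformal covariance, $u$ corresponds to a positive function $V$ with $L(\hat g)V>0$, and $V=|y|^{n-2N}u$ near $p$. After multiplication by a constant, $V$ has the asserted form.
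\end{proof}

\begin{proof}[Proof of Theorem \ref{up} for odd $N<\frac n2$]
We fix a metric $g$ on $M$ and large numbers $k$, $\Lambda$, $R$, chosen in this order. Let $\{x_i\}$ be a maximal $\Lambda$-separated set in $(M,R^2g)$. The volumes of its Voronoi cells have the form $\lambda_i^{n-2N}\Lambda^n$, where the $\lambda_i$ lie in a fixed compact subset of $(0,\infty)$.

In normal coordinates $x$ at $x_i$, we insert the metric $\hat g$ of Proposition \ref{bubble}, dilated by $\lambda_i$. We interpolate with $R^2g$ in an annulus of fixed size on which the dilated metric is Euclidean. Let $B_i$ be a ball of fixed radius which contains the modified region. Put $V_i(x)=V(x/\lambda_i)$ and $\ell=k\Lambda$. Let $\chi$ be a radial cut-off function which equals $1$ on the ball of radius $\frac12$ and is supported in the unit ball. We define
$$
u=1+\sum_i\chi(x/\ell)\,(V_i-1),
$$
where each summand is written in its own coordinates.

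As $R\to\infty$, the metric $R^2g$ becomes Euclidean on balls of radius $3\ell$, and the coordinate changes approach Euclidean motions, uniformly on $M$. So it suffices to prove positive lower bounds for $u$ and $Lu$ when the background is Euclidean, uniformly in the position of the points.

On $B_i$, the summands with index different from $i$ add up to $O(k^n\Lambda^{2N-n})$ in $C^{2N}$. For large $\Lambda$, the positivity of $u$ and $Lu$ on $B_i$ therefore follows from Proposition \ref{bubble}. The same estimate for the distant summands and $\inf V>0$ show that $u>0$ everywhere.

Outside the balls $B_i$ we have $L=(-\Delta)^N$. Let
$$
\sigma=-\big[(-\Delta)^N,\chi\big]\,|x|^{2N-n}\in C_c^\infty(\R^n\setminus0).
$$
The distribution $(-\Delta)^N(\chi|x|^{2N-n})$ equals $\gamma\delta_0-\sigma$ with $\gamma>0$, and it has integral zero. Hence $\int\sigma=\gamma$. Since $\chi\,LV_i\ge0$, we find
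$$
Lu(z)\ge\sum_{|z-x_i|\le\ell}\Big(a\lambda_i^{n-2N}\ell^{-n}\sigma\Big(\frac{z-x_i}\ell\Big)-C\ell^{-n-2}\Big).
$$
By the choice of the $\lambda_i$, the first terms form a Riemann sum of mesh $O(1/k)$ for $a\Lambda^{-n}\int\sigma$. There are $O(k^n)$ summands. Thus
$$
Lu\ge\Lambda^{-n}\big(a\gamma-Ck^{-1}-C\ell^{-2}\big)>0 .
$$
By \eqref{law}, the proof is complete.
\end{proof}

This finishes the proof of Theorem \ref{up}, and hence that of Theorem \ref{main}.

\section{Further comments and open problems}\label{s-com}

It is instructive to see where the excluded cases break down. For $n=4$, the last factor in \eqref{ein} has no constant term, so the argument of Section \ref{s-even} fails. The necks of Section \ref{s-crit} require $n\ge6$. For $N=1$, cutting off the Schwarzschild metric at radius $R_0$ changes the total curvature by an amount of the size of its mass. In general this error is $O(R_0^{2-2N})$, which is negligible only for $N>1$.

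In dimension four, positive $Q$-curvature requires a metric with $\int|\mathrm{Weyl}|^2<32\pi^2\chi(M)$. It would be interesting to characterize the manifolds on which such a metric exists. For odd $n$, the curvatures $Q_{2N}$ are also defined for $2N>n$. We have not treated this range, whose first case is $Q_4$ in dimension three.

Finally, Theorem \ref{main} shows that topological restrictions can only come from combining the positivity of $Q_{2N}$ with further hypotheses. The natural question which remains is to determine the manifolds on which $Q_2,Q_4,\dots,Q_{2N}$ can be positive simultaneously.

\begin{thebibliography}{GJMS}
\bibitem[Br]{Br} T. Branson, Sharp inequalities, the functional determinant, and the complementary series, Trans. Amer. Math. Soc. 347 (1995).
\bibitem[CLY]{CLY} J. S. Case, Y.-J. Lin and W. Yuan, Conformally variational Riemannian invariants, Trans. Amer. Math. Soc. 371 (2019).
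\bibitem[CY]{CY} S.-Y. A. Chang and P. Yang, Extremal metrics of zeta function determinants on 4-manifolds, Ann. of Math. 142 (1995).
\bibitem[CKL]{CKL} W.-C. Chen, W.-T. Kao and C.-K. Lien, Generic strong regularity and the Branson--Gover conjecture, arXiv:2611.30498.
\bibitem[CM]{CM} D. Cioranescu and F. Murat, Un terme \'etrange venu d'ailleurs, Coll\`ege de France Seminar II, Pitman, 1982.
\bibitem[DM]{DM} Z. Djadli and A. Malchiodi, Existence of conformal metrics with constant $Q$-curvature, Ann. of Math. 168 (2008).
\bibitem[FL]{FL} A. Fathi and F. Laudenbach, Diff\'eomorphismes pseudo-Anosov et d\'ecomposition de Heegaard, C. R. Acad. Sci. Paris 291 (1980).
\bibitem[FG1]{FG1} C. Fefferman and C. R. Graham, The ambient metric, Ann. of Math. Studies 178, 2012.
\bibitem[FG2]{FG2} C. Fefferman and C. R. Graham, Juhl's formulae for GJMS operators and $Q$-curvatures, J. Amer. Math. Soc. 26 (2013).
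\bibitem[GLW]{GLW} L. Gong, M. Li and J. Wei, A counterexample to a strong maximum principle for the sixth-order GJMS operator, arXiv:2608.24148.
\bibitem[GoL]{GoL} A. R. Gover and F. Leitner, A sub-product construction of Poincar\'e-Einstein metrics, Internat. J. Math. 20 (2009).
\bibitem[GJMS]{GJMS} C. R. Graham, R. Jenne, L. Mason and G. Sparling, Conformally invariant powers of the Laplacian I, J. London Math. Soc. 46 (1992).
\bibitem[GrL]{GrL} M. Gromov and H. B. Lawson, Spin and scalar curvature in the presence of a fundamental group I, Ann. of Math. 111 (1980).
\bibitem[GPY]{GPY} D. Gross, M. Perry and L. Yaffe, Instability of flat space at finite temperature, Phys. Rev. D 25 (1982).
\bibitem[GM]{GM} M. Gursky and A. Malchiodi, A strong maximum principle for the Paneitz operator and a non-local flow for the $Q$-curvature, J. Eur. Math. Soc. 17 (2015).
\bibitem[HY]{HY} F. Hang and P. Yang, $Q$-curvature on a class of manifolds with dimension at least 5, Comm. Pure Appl. Math. 69 (2016).
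\bibitem[Hir]{Hir} M. Hirsch, The imbedding of bounding manifolds in Euclidean space, Ann. of Math. 74 (1961).
\bibitem[Hit]{Hit} N. Hitchin, Harmonic spinors, Adv. Math. 14 (1974).
\bibitem[J1]{J1} A. Juhl, On conformally covariant powers of the Laplacian, arXiv:0905.3992.
\bibitem[J2]{J2} A. Juhl, Explicit formulas for GJMS-operators and $Q$-curvatures, Geom. Funct. Anal. 23 (2013).
\bibitem[J3]{J3} A. Juhl, On the recursive structure of Branson's $Q$-curvature, Math. Res. Lett. 21 (2014).
\bibitem[KW]{KW} J. Kazdan and F. Warner, Existence and conformal deformation of metrics with prescribed Gaussian and scalar curvatures, Ann. of Math. 101 (1975).
\bibitem[LY]{LY} Y.-J. Lin and W. Yuan, Deformations of $Q$-curvature I, Calc. Var. 55 (2016).
\bibitem[Lo1]{Lo1} J. Lohkamp, Metrics of negative Ricci curvature, Ann. of Math. 140 (1994).
\bibitem[Lo2]{Lo2} J. Lohkamp, Curvature $h$-principles, Ann. of Math. 142 (1995).
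\bibitem[MN]{MN} S. Mazumdar and C. B. Ndiaye, Barycenter technique for the higher order $Q$-curvature equation, arXiv:2603.06249.
\bibitem[MV]{MV} S. Mazumdar and J. V\'etois, Existence results for the higher-order $Q$-curvature equation, Calc. Var. 63 (2024).
\bibitem[Na]{Na} J. Nash, $C^1$ isometric imbeddings, Ann. of Math. 60 (1954).
\bibitem[Nd]{Nd} C. B. Ndiaye, Constant $Q$-curvature metrics in arbitrary dimension, J. Funct. Anal. 251 (2007).
\bibitem[Ot]{Ot} J.-P. Otal, Le th\'eor\`eme d'hyperbolisation pour les vari\'et\'es fibr\'ees de dimension 3, Ast\'erisque 235 (1996).
\bibitem[SY]{SY} R. Schoen and S.-T. Yau, On the structure of manifolds with positive scalar curvature, Manuscripta Math. 28 (1979).
\end{thebibliography}

\end{document}
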